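\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cn}{\mathcal{C}_n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sn}{sn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Best constant and extremals for the critical Sobolev inequality between the gradient and the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the best constant in the Sobolev inequality $\|\nabla u\|_{2n/(n-2)}\le C\|\Delta u\|_2$ on $\R^n$. First, we compute it for every $n\ge4$, and we obtain sharp versions on the sphere and on the hyperbolic space. The proof reduces the inequality to a first order problem on an interval, by means of a sharp estimate of Michael-Simon type on the level sets of $u$. Next, we find all the extremals. They are radial for $n\ge5$, and they are the M\"obius images of the radial ones for $n=4$. For $n=3$ we show that radial functions are not optimal.
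\end{abstract}
\vskip 0.2truein

\noindent 2020 Mathematics Subject Classification: 46E35, 35A23, 35J30, 53C42.

\noindent Key words: Second order Sobolev inequality, Best constant, Extremals, Symmetry breaking, Michael-Simon inequality.

\section{Introduction}

Let $n\ge3$ and $q=2n/(n-2)$, and let $\sigma_n$ be the area of the unit sphere $\Sp^n\subset\R^{n+1}$. We will work in the space
$$
\D=\{u\in W^{2,2}_{loc}(\R^n):\ \nabla u\in L^q(\R^n),\ D^2u\in L^2(\R^n)\}.
$$
Aubin \cite{Aubin1} and Talenti \cite{Talenti1} proved that the best constant in the Sobolev inequality
\begin{equation}\label{sobolev}
\int_{\R^n}|\nabla w|^2\ud x\ge S_n\|w\|_q^2\qquad\mbox{is}\qquad S_n=\frac{n(n-2)}{4}\,\sigma_n^{2/n}.
\end{equation}
Applying \eqref{sobolev} to $w=|\nabla u|$, and recalling that $\|D^2u\|_2=\|\Delta u\|_2$, one gets
\begin{equation}\label{main}
\int_{\R^n}|\Delta u|^2\ud x\ge S_n^{*}\,\|\nabla u\|_q^2,\qquad u\in\D,
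\end{equation}
with a best constant $S_n^*\ge S_n$. Equivalently, $S_n^*$ is the best Sobolev constant for curl-free vector fields.

The other critical inequality of second order, with $\|u\|_{2n/(n-4)}$ on the right side, is well understood. Its extremals are radial and explicit, see Lieb \cite{Lieb} and Swanson \cite{Swanson}. Those results rest on rearrangements and on the positivity of the Riesz kernel, which are of no help in \eqref{main}: the relevant kernel $x/|x|^n$ is vector valued, and $|\nabla u|$ is not radially decreasing even if $u$ is. The concentration-compactness principle of Lions \cite{Lions} is the standard way to produce extremals for such inequalities, but it gives neither their shape nor the constant. To our knowledge, the value of $S_n^*$ and the symmetry of the extremals have remained open in every dimension.

Sharp results comparing $\nabla u$ with $\Delta u$ are available when the gradient is measured in a quadratic norm. We mention \cite{TZ,Cazacu} for the Hardy-Rellich inequality, \cite{CFL} for second order uncertainty principles, and the recent proof of the P\'olya-Szeg\H{o} buckling conjecture up to dimension $47$ by Dai, Sun and Zhang \cite{DSZ}. Ignat, Nahon and Nguyen \cite{INN} found a symmetrization for gradient fields in dimensions $n\ge5$, which replaces $|\nabla u|$ by its quadratic mean over spheres. It lowers $\|\nabla u\|_q$ when $q>2$, so it does not apply to \eqref{main}.

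Our first result gives the constant for $n\ge4$. For $K=0,1,-1$, let $\M^n_K$ stand for $\R^n$, $\Sp^n$ and the hyperbolic space, respectively, and put
\begin{equation}\label{Cn}
\Cn=\Big(\frac{n}{n-2}\Big)^{\frac{2(n-1)}{n}}S_n .
\end{equation}

\begin{theorem}\label{thm1}
Let $n\ge4$ and $K\in\{0,1,-1\}$. Then every $u\in C_0^\infty(\M_K^n)$ satisfies
$$
\int_{\M^n_K}|\Delta u|^2\ud x+\frac{n(n-2)}{4}K\int_{\M^n_K}|\nabla u|^2\ud x\ \ge\ \Cn\Big(\int_{\M^n_K}|\nabla u|^{\frac{2n}{n-2}}\ud x\Big)^{\frac{n-2}{n}},
$$
and $\Cn$ cannot be increased in any of the three spaces. In particular, $S_n^*=\Cn$.
\end{theorem}

Since $\sigma_{n-1}\nabla u=(x/|x|^n)*\Delta u$, the Euclidean case can be restated as follows.

\begin{corollary}\label{coro}
For $n\ge4$, the convolution with $x/|x|^n$ has norm $\sigma_{n-1}\Cn^{-1/2}$ from $L^2(\R^n)$ to $L^q(\R^n;\R^n)$. In dimension four, the inequality
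$$
\int_{\R^4}|\nabla u|^4\ud x\le\frac{3}{256\pi^2}\Big(\int_{\R^4}|\Delta u|^2\ud x\Big)^2
$$
holds on $\D$ and is sharp.
\end{corollary}

The plan of the proof partly resembles the work of de Oliveira and Macedo \cite{dOM} on the Adams inequality. They pass to a radial profile through the level set comparison of Talenti \cite{Talenti2}, lower the order with sharp Hardy inequalities, and solve the resulting first order problem in one variable. A concentration-compactness alternative then turns a strict inequality into the existence of an extremal.

Talenti's theorem compares gradients only in $L^r$ with $r\le2$, so here the one-dimensional profile has to be built differently. We use two moments of $|\nabla u|$ on the level sets of $u$. The isoperimetric inequality is replaced by a sharp Sobolev inequality on these hypersurfaces (Theorem~\ref{MS} below), and it is in the proof of this inequality that the concentration-compactness alternative enters. The idea of applying the Michael-Simon inequality \cite{MS} to $|\nabla u|^{1/2}$ on level sets is due to Cabr\'e \cite{Cabre}, who used it, without sharp constants, in the regularity theory of semilinear equations.

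The same argument leaves a remainder term, from which we obtain the extremals. Set
$$
U(x)=\int_{|x|}^\infty s\,\big(1+s^{\frac{2n}{n-2}}\big)^{-\frac{n-2}{2}}\ud s .
$$

\begin{theorem}\label{thm2}
Let $n\ge4$ and let $u\in\D$ be nonconstant.
\begin{itemize}
\item[$(i)$] If $n\ge5$, equality holds in \eqref{main} if and only if $u(x)=\alpha U(\gamma(x-a))+c$.
\item[$(ii)$] If $n=4$, equality holds in \eqref{main} if and only if
$$
u(x)=\alpha\arctan\big(\gamma|x-a|^2\big)+c\qquad\mbox{or}\qquad u(x)=\alpha\arctan\Big(\gamma\frac{|x-a|^2}{|x-a'|^2}\Big)+c .
$$
\end{itemize}
Here $\alpha\neq0$, $\gamma>0$, $c\in\R$, and $a\ne a'$ are points of $\R^n$.
\end{theorem}

Thus radial and nonradial extremals coexist in dimension four. Below this dimension the symmetry is lost.

\begin{theorem}\label{thm3}
Let $n=3$. Then $S_3^*\le3S_3$, whereas the best constant in \eqref{main} among radial functions is $\mathcal{C}_3=3^{4/3}S_3$. Hence no extremal is radial about any point.
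\end{theorem}

These results settle the symmetry question for \eqref{main} in all dimensions. We do not determine the exact value of $S_3^*$.

The rest of the paper has four sections. Section~\ref{prelim} collects the known results we need and two inequalities in one variable. In Section~\ref{levels} we prove the estimate of Michael-Simon type and Theorem~\ref{thm1}. Section~\ref{extremals} contains the proof of Theorem~\ref{thm2}. In Section~\ref{three} we prove Theorem~\ref{thm3} with a test function.

\section{Preliminaries}\label{prelim}

\subsection{Concentration-compactness alternative and conformal balancing}

We will use the alternative in the form given by Aubin \cite{Aubin2}.

\begin{theorem}\label{aubin}
Let $\Sigma$ be a closed connected Riemannian manifold of dimension $k\ge3$ and let $V\in C^\infty(\Sigma)$ be positive. If
$$
\inf\Big\{\int_\Sigma|\nabla w|^2+Vw^2:\ w\in W^{1,2}(\Sigma),\ \|w\|_{\frac{2k}{k-2}}=1\Big\}<S_k,
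$$
then the infimum is attained by a smooth positive function.
\end{theorem}

The first fact below is Hersch's lemma \cite{Hersch,LiYau}. The second one is the monotonicity formula \cite[\S17]{Simon} for the cone over $\Sigma$.

\begin{proposition}\label{facts}
\begin{itemize}
\item[$(i)$] Every finite Borel measure on $\Sp^d$ without atoms is carried by some M\"obius transformation of $\Sp^d$ to a measure with barycenter $0\in\R^{d+1}$.
\item[$(ii)$] A closed $k$-dimensional minimal submanifold $\Sigma$ immersed in $\Sp^d$ has volume at least $\sigma_k$.
\end{itemize}
\end{proposition}

We also need a density property of $\D$.

\begin{lemma}\label{density}
For each $u\in\D$ there are $u_j\in C_0^\infty(\R^n\setminus\{0\})$ with $D^2u_j\to D^2u$ in $L^2$ and $\nabla u_j\to\nabla u$ in $L^q$. If $n=4$, composition with a M\"obius transformation preserves $\D$, $\|\Delta u\|_2$ and $\|\nabla u\|_4$.
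\end{lemma}

\begin{proof}
Let $f\in L^2$ be orthogonal to $\Delta C_0^\infty(\R^n\setminus\{0\})$. Then $\Delta f$ is supported at the origin, so $\hat f$ is a polynomial divided by $|\xi|^2$. Such a function is in $L^2$ only if it vanishes. Hence we can choose $u_j$ with $\Delta u_j\to\Delta u$ in $L^2$. By \eqref{sobolev}, $\nabla u_j$ converges in $L^q$. The limit differs from $\nabla u$ by a harmonic field in $L^q$, which is zero.

Let $n=4$ and $I(x)=x/|x|^2$. On $C_0^\infty(\R^4\setminus\{0\})$, the map $u\mapsto u\circ I$ preserves $\|\nabla u\|_4$. It preserves $\|\Delta u\|_2$ because $\Delta^2(u\circ I)=|x|^{-8}(\Delta^2u)\circ I$. The claim follows by density, since $I$ and the similarities generate the M\"obius group.
\end{proof}

\subsection{One-dimensional inequalities}

From now on we write
$$
E_K(u)=\int_{\M^n_K}\Big(|\Delta u|^2+\frac{n(n-2)}4K|\nabla u|^2\Big)\ud x .
$$
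Radial functions are covered by the inequality of Bliss \cite{Bliss}.

\begin{lemma}\label{radial}
Let $n\ge3$. The infimum of $E_K(u)/\|\nabla u\|_q^2$ over $C_0^\infty(\M_K^n)$ is at most $\Cn$. Every radial $u\in\D$ satisfies $E_0(u)\ge\Cn\|\nabla u\|_q^2$, with equality if and only if $u(x)=\alpha U(\gamma x)+c$ for some $\alpha,c\in\R$ and $\gamma>0$.
\end{lemma}

\begin{proof}
For $K=0,1,-1$, let $\sn r=r,\ \sin r,\ \sinh r$ and $t=\log r,\ \log\tan\frac r2,\ \log\tanh\frac r2$, respectively. Given a smooth $\phi$ with compact support in the range of $t$, define a radial $u\in C_0^\infty(\M^n_K)$ by $u_r=(\sn r)^{-(n-2)/2}\phi(t)$. Then
$$
\Delta u=(\sn r)^{-n/2}\Big(\phi'+\frac n2\,(\sn' r)\,\phi\Big).
$$
Moreover, $\mathrm{d}r=\sn r\ud t$, $(\sn'r)^2=1-K\sn^2r$ and $\frac{\mathrm{d}}{\mathrm{d}t}\sn'r=-K\sn^2r$. An integration by parts gives
\begin{equation}\label{emden}
E_K(u)=\sigma_{n-1}\int\Big(\phi'^2+\frac{n^2}4\phi^2\Big)\ud t,\qquad \|\nabla u\|_q^q=\sigma_{n-1}\int|\phi|^q\ud t .
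\end{equation}
For $K=0$ these formulas extend by density to all radial $u\in\D$, which correspond to $\phi\in W^{1,2}(\R)$.

With $(n-2)^2/4$ in place of $n^2/4$, the quotient given by \eqref{emden} is that of \eqref{sobolev} for radial functions. Its minimum is $S_n$, attained only by multiples of translates of $(\cosh t)^{-(n-2)/2}$, see \cite{Bliss,Talenti1}. After the dilation of $t$ by $n/(n-2)$, the minimum becomes $\Cn$ and the minimizer becomes $(\cosh\frac{nt}{n-2})^{-(n-2)/2}$. For $K=0$ this corresponds to a multiple of $U$. By translation invariance, the infimum is the same on a half-line, which covers $K=-1$.
\end{proof}

For general functions we will arrive at a different problem in one variable. Fix the notation
\begin{equation}\label{constants}
k=n-1,\qquad \beta=\frac{2(n-1)}{n-2}=1+\frac q2,\qquad \kappa=\frac{n^2}{4}\sigma_k^{2/k},\qquad\lambda=\frac{n-2}{n}\,\Cn .
\end{equation}
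Define $\theta:(0,1)\to(0,\pi)$ and $f_*:(0,1)\to\R$ by
$$
z=\frac{\sigma_k}{\sigma_n}\int_0^{\theta(z)}\sin^ks\ud s,\qquad f_*(z)=\sqrt\lambda\,\cot\theta(z).
$$

\begin{lemma}\label{oneD}
Let $f\in L^2(0,1)$ have mean zero, and suppose that $y(z)=\beta\int_0^zf$ is positive almost everywhere. Then
$$
\int_0^1\big(f^2+\kappa\,y^{-2/k}\big)\ud z\ge\Cn+\int_0^1(f-f_*)^2\ud z .
$$
\end{lemma}

\begin{proof}
Put $y_*=(\kappa/\lambda)^{k/2}\sin^k\theta$. Since $\theta'=\sigma_n/(\sigma_k\sin^k\theta)$ and $\lambda^{n/2}=\frac{n-2}{n}(\frac n2)^n\sigma_n$, we have
$$
y_*'=\beta f_*\qquad\mbox{and}\qquad\kappa\,y_*^{-2/k}=\lambda+f_*^2 .
$$
Differentiating the second identity yields $f_*'=-\frac{\beta\kappa}{k}y_*^{-1-2/k}$. Thus, by convexity of $y\mapsto y^{-2/k}$,
$$
\kappa\,y^{-2/k}\ge\lambda+f_*^2+\frac2\beta f_*'\,(y-y_*).
$$
As $z\to0$ we have $f_*=O(z^{-1/n})$, $f_*'=O(z^{-1-1/n})$ and $y-y_*=O(z^{1/2})$, and similarly as $z\to1$. So the last term integrates by parts to $-2\int_0^1f_*(f-f_*)$. It follows that
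$$
\int_0^1\big(f^2+\kappa\,y^{-2/k}\big)\ud z\ge\int_0^1(f-f_*)^2\ud z+\lambda+2\int_0^1f_*^2\ud z .
$$
Finally, $\int_0^\pi\sin^{k-2}s\cos^2s\ud s=\frac1{k-1}\int_0^\pi\sin^ks\ud s$. Hence $\int_0^1f_*^2=\lambda/(n-2)$, and the last two terms add up to $\Cn$.
\end{proof}

\section{The Laplacian energy along level sets}\label{levels}

In this section we prove Theorem~\ref{thm1}. We begin with the inequality that will be applied on each level set.

\subsection{General estimate of Michael-Simon type}

Let $\Sigma$ be a closed $k$-dimensional submanifold immersed in $\M^d_K$, with $3\le k<d$. Denote by $A$ its second fundamental form, by $H$ the trace of $A$, and by $\mathring A$ the traceless part of $A$. Set
$$
Q_\Sigma(w)=\int_\Sigma\Big(\frac{4k}{k-2}|\nabla w|^2+\big(|H|^2+k^2K\big)w^2\Big).
$$
The next result is an $L^2$ version of the Michael-Simon inequality \cite{MS}, with equality for constant functions on geodesic spheres. For the $L^1$ version, see Brendle \cite{Brendle}. We have not found this statement in the literature. Its proof combines the second variation argument of Frank and Lieb \cite{FrankLieb} with conformal balancing on submanifolds, as used by Li and Yau \cite{LiYau} and by El Soufi and Ilias \cite{ESI}.

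\begin{theorem}\label{MS}
For every $w\in W^{1,2}(\Sigma)$,
$$
Q_\Sigma(w)\ge k^2\sigma_k^{2/k}\Big(\int_\Sigma|w|^{\frac{2k}{k-2}}\Big)^{\frac{k-2}{k}} .
$$
\end{theorem}

\begin{proof}
Write $r=2k/(k-2)$. Since $2/r<1$, we may assume that $\Sigma$ is connected. If $R$ is the scalar curvature of $\Sigma$, the Gauss equation reads $|H|^2+k^2K=\frac{k}{k-1}(R+|\mathring A|^2)$. Therefore
$$
Q_\Sigma(w)=\frac{k}{k-1}\int_\Sigma\Big(\frac{4(k-1)}{k-2}|\nabla w|^2+\big(R+|\mathring A|^2\big)w^2\Big).
$$
Suppose that a conformal change of the ambient metric multiplies the metric of $\Sigma$ by $\rho^{4/(k-2)}$. Then $|\mathring A|^2$ is multiplied by $\rho^{-4/(k-2)}$. By the transformation law of the conformal Laplacian, $Q_\Sigma(w)$ and $\|w\|_r$ do not change if $w$ is replaced by $w/\rho$. Hence we may assume that $K=1$, and we are free to move $\Sigma$ by M\"obius transformations of $\Sp^d$.

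Let $\mu=\inf\{Q_\Sigma(w):\|w\|_r=1\}$, and assume by contradiction that
$$
\mu<k^2\sigma_k^{2/k}=\frac{4k}{k-2}S_k .
$$
By Theorem~\ref{aubin} there is a smooth positive minimizer $w$. By Proposition~\ref{facts}$(i)$ we can arrange that
\begin{equation}\label{balanced}
\int_\Sigma w^rx_i=0,\qquad i=1,\dots,d+1,
\end{equation}
where $x_i$ are the coordinates of $\R^{d+1}$. Let $\varphi$ be smooth with $\int_\Sigma w^r\varphi=0$. The Euler-Lagrange equation and the second variation at $w$ give, respectively,
$$
Q_\Sigma(w\varphi)=\frac{4k}{k-2}\int_\Sigma w^2|\nabla\varphi|^2+\mu\int_\Sigma w^r\varphi^2
\qquad\mbox{and}\qquad
Q_\Sigma(w\varphi)\ge(r-1)\mu\int_\Sigma w^r\varphi^2 .
$$
As $r-2=4/(k-2)$, we obtain $k\int_\Sigma w^2|\nabla\varphi|^2\ge\mu\int_\Sigma w^r\varphi^2$. In view of \eqref{balanced} we may take $\varphi=x_i$. Summing over $i$, with $\sum x_i^2=1$ and $\sum|\nabla x_i|^2=k$, we find
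$$
k^2\int_\Sigma w^2\ \ge\ \mu\ =\ k^2\int_\Sigma w^2+\int_\Sigma\Big(\frac{4k}{k-2}|\nabla w|^2+|H|^2w^2\Big).
$$
Thus $w$ is constant and $\Sigma$ is minimal in $\Sp^d$. Then $\mu=k^2|\Sigma|^{2/k}$, and Proposition~\ref{facts}$(ii)$ gives $\mu\ge k^2\sigma_k^{2/k}$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Let $n\ge4$, and let $k,\beta,\kappa$ be as in \eqref{constants}. Given $u$, put $g=|\nabla u|$ and $\mathcal O=\{g>0\}$. On $\mathcal O$ we split the Hessian along $\nu=\nabla u/g$ as follows:
\begin{itemize}
\item $p=D^2u(\nu,\nu)$ and $h=\Delta u-p$;
\item $\tau=\nabla g-p\nu$, the gradient of $g$ along the level set;
\item $\Theta$, the traceless part of the restriction of $D^2u$ to $\nu^\perp$.
\end{itemize}
Up to sign, $h=gH$ and $\Theta=g\mathring A$, where $H$ and $\mathring A$ refer to the level set of $u$. We have
\begin{equation}\label{hessian}
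|\Delta u|^2=(p+h)^2,\qquad|D^2u|^2=p^2+2|\tau|^2+\frac{h^2}{k}+|\Theta|^2\qquad\mbox{in }\mathcal O,
\end{equation}
and $D^2u=0$ almost everywhere outside $\mathcal O$. Finally, set
$$
P=p+\frac h\beta,\qquad b=1-\frac1\beta=\frac{n}{2k},\qquad c_n=\frac{3(n-4)}{2(n-3)} .
$$
The combination $P$ is chosen because
\begin{equation}\label{divergence}
\dv\big(g^{\beta-1}\nabla u\big)=\beta\,g^{q/2}P\qquad\mbox{in }\mathcal O .
\end{equation}

\begin{lemma}\label{splitting}
For every $u\in C_0^\infty(\M^n_K)$,
$$
E_K(u)=\int_{\mathcal O}P^2\ud x+b^2\int_{\mathcal O}\Big(\frac{k}{k-2}|\tau|^2+h^2+k^2Kg^2\Big)\ud x+b\int_{\mathcal O}\big(|\Theta|^2+c_n|\tau|^2\big)\ud x .
$$
\end{lemma}

\begin{proof}
Bochner's formula gives $\int|\Delta u|^2=\int(|D^2u|^2+kKg^2)$. Therefore
$$
E_K(u)=\int\Big((1-b)|\Delta u|^2+b|D^2u|^2+\Big(bk+\frac{n(n-2)}4\Big)Kg^2\Big)\ud x .
$$
Now insert \eqref{hessian} and use the identities
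$$
(1-b)(p+h)^2+b\Big(p^2+\frac{h^2}k\Big)=P^2+b^2h^2,\qquad bk+\frac{n(n-2)}4=b^2k^2,\qquad 2=\frac{bk}{k-2}+c_n .
$$
The first one holds because $1-b=1/\beta$ and $1-b+1/k=b$.
\end{proof}

Note that $c_n\ge0$ for $n\ge4$, and $c_n>0$ for $n\ge5$. When $\|\nabla u\|_q=1$, we label the level sets by the mass lying below them:
\begin{equation}\label{mass}
z(t)=\int_{\{u<t\}}g^q\ud x,\qquad\zeta(x)=z(u(x)).
\end{equation}

\begin{proposition}\label{remainder}
Let $u\in C_0^\infty(\M_K^n)$ with $\|\nabla u\|_q=1$. Then
\begin{equation}\label{rem-ineq}
E_K(u)\ge\Cn+\int_{\mathcal O}\Big(\big(P-f_*(\zeta)g^{q/2}\big)^2+b|\Theta|^2+b\,c_n|\tau|^2\Big)\ud x .
\end{equation}
\end{proposition}

\begin{proof}
By Sard's theorem, almost every $t$ is a nonzero regular value of $u$. For such $t$, the set $\Sigma_t=\{u=t\}$ is empty or a closed hypersurface. Define
$$
m(t)=\int_{\Sigma_t}g^{q-1},\qquad M(t)=\int_{\Sigma_t}g^{\beta}.
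$$
By the coarea formula, $z$ is absolutely continuous and $z'=m$. Hence $\zeta$ carries the measure $g^q\ud x$ to the Lebesgue measure on $(0,1)$. In other words, $\varphi\mapsto\varphi(\zeta)g^{q/2}$ is an isometry from $L^2(0,1)$ into $L^2(\mathcal O)$. Let $f(\zeta)g^{q/2}$ be the orthogonal projection of $P$ on its range. Then
\begin{equation}\label{pythagoras}
\begin{aligned}
\int_{\mathcal O}P^2\ud x&=\int_0^1f^2\ud z+\int_{\mathcal O}\big(P-f(\zeta)g^{q/2}\big)^2\ud x,\\
\int_{\mathcal O}\big(P-f_*(\zeta)g^{q/2}\big)^2\ud x&=\int_0^1(f-f_*)^2\ud z+\int_{\mathcal O}\big(P-f(\zeta)g^{q/2}\big)^2\ud x .
\end{aligned}
\end{equation}

Put $y(z)=\beta\int_0^zf$. The field $g^{\beta-1}\nabla u$ is of class $C^1$, has compact support, and its divergence vanishes outside $\mathcal O$. So \eqref{divergence} gives $\int_0^1f=\int_{\mathcal O}g^{q/2}P\ud x=0$. The sets $\{u<t\}$ and $\{\zeta<z(t)\}$ differ by a null set of $g^q\ud x$. Thus, by the divergence theorem,
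\begin{equation}\label{profile}
y(z(t))=\beta\int_{\{u<t\}\cap\mathcal O}g^{q/2}P\ud x=M(t)\qquad\mbox{for almost every }t .
\end{equation}
In particular, $y>0$ almost everywhere in $(0,1)$.

We next estimate the second term in Lemma~\ref{splitting}. Since $q-1=1+2\beta/k$, H\"older's inequality yields
$$
m(t)\le M(t)^{2/k}\Big(\int_{\Sigma_t}g^{\frac{k}{k-2}}\Big)^{\frac{k-2}{k}} .
$$
Applying Theorem~\ref{MS} to $w=\sqrt g$ on a nonempty $\Sigma_t$, we get
$$
\int_{\Sigma_t}\frac1g\Big(\frac{k}{k-2}|\tau|^2+h^2+k^2Kg^2\Big)=Q_{\Sigma_t}(\sqrt g)\ge k^2\sigma_k^{2/k}\,m(t)\,M(t)^{-2/k}.
$$
Now integrate in $t$. Using the coarea formula, \eqref{profile} and $b^2k^2\sigma_k^{2/k}=\kappa$, we arrive at
\begin{equation}\label{tangential}
b^2\int_{\mathcal O}\Big(\frac{k}{k-2}|\tau|^2+h^2+k^2Kg^2\Big)\ud x\ge\kappa\int_0^1y^{-2/k}\ud z .
\end{equation}
Inequality \eqref{rem-ineq} follows from Lemma~\ref{splitting}, \eqref{pythagoras}, \eqref{tangential} and Lemma~\ref{oneD}.
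\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The inequality follows from Proposition~\ref{remainder} by homogeneity, and the constant is optimal by Lemma~\ref{radial}. For $K=0$ it extends to $\D$ by Lemma~\ref{density}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{extremals}

For $n=4$ we have $U(x)=\frac12\arctan|x|^{-2}$. Hence the functions in $(ii)$ are precisely the compositions of $\alpha U+c$ with M\"obius transformations. By Lemmas~\ref{density} and \ref{radial}, all the functions listed in Theorem~\ref{thm2} are extremals.

Conversely, let $u\in\D$ be an extremal with $\|\nabla u\|_q=1$. It is a weak solution of
\begin{equation}\label{EL}
\Delta^2u=-\Cn\dv\big(g^{q-2}\nabla u\big).
\end{equation}
We start with its regularity, using the standard lifting argument (cf. \cite{ChenLi}).

\begin{lemma}\label{regularity}
The field $\nabla u$ is of class $C^1$, is Lipschitz, and tends to $0$ at infinity. Moreover, $u$ is real analytic in $\mathcal O$.
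\end{lemma}

\begin{proof}
Let $\Pi=\nabla\Delta^{-1}\dv$ and $T=(-\Delta)^{-1}\Pi$. The operator $\Pi$ is bounded on $L^r$ for $1<r<\infty$. So $T$ maps $L^r$ into $L^s$ whenever $1<r<n/2$ and $1/s=1/r-2/n$. With $X=\nabla u$ and $V=\Cn g^{q-2}\in L^{n/2}$, equation \eqref{EL} reads $X=T(VX)$.

Suppose that $X\in L^{s_0}$ for some $s_0\ge q$, and let $s\in[s_0,\infty)$ satisfy $1/s\ge1/s_0-2/n$. Write $V=V_1+V_2$, where $V_2$ is bounded with compact support and $\|V_1\|_{n/2}$ is small. Then $Y\mapsto T(V_1Y)$ is a contraction on both $L^q$ and $L^s$, and $T(V_2X)\in L^q\cap L^s$. The Neumann series shows that $X\in L^s$. After finitely many steps, $X\in L^s$ for any given $s\in[q,\infty)$.

Consequently, $\Delta X=-\Pi(VX)\in L^s$ for all large $s$, and $X\in W^{2,s}(\R^n)$ for some $s>n$. This proves the first assertion. In $\mathcal O$ the equation \eqref{EL} is elliptic with analytic nonlinearity. So $u$ is smooth there by the Schauder estimates, and analytic by Morrey's theorem \cite{Morrey}.
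\end{proof}

\begin{lemma}\label{vanishing}
In $\mathcal O$ we have $\Theta=0$ and $P=f_*(\zeta)g^{q/2}$. If $n\ge5$, then also $\tau=0$.
\end{lemma}

\begin{proof}
Take $u_j$ as in Lemma~\ref{density}, normalized by $\|\nabla u_j\|_q=1$. Along a subsequence, $D^2u_j\to D^2u$ and $\nabla u_j\to\nabla u$ almost everywhere, and $u_j-\ell_j\to u$ almost everywhere for suitable constants $\ell_j$. We have $g_j^q\to g^q$ in $L^1$, and $g=0$ almost everywhere on each level set of $u$. Hence the functions $\zeta_j$ given by \eqref{mass} converge to $\zeta$ almost everywhere.

The function $\zeta$ is continuous, and $0<\zeta<1$ in $\mathcal O$. Thus the integrand in \eqref{rem-ineq} converges almost everywhere in $\mathcal O$. Since $E_0(u_j)\to\Cn$, Fatou's lemma shows that its limit vanishes almost everywhere in $\mathcal O$, and so everywhere by continuity.
\end{proof}

\begin{lemma}\label{annulus}
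If $n\ge5$, then after a translation $u$ is radial in some annulus contained in $\mathcal O$. If $n=4$, the same holds after composing $u$ with a M\"obius transformation.
\end{lemma}

\begin{proof}
We first claim that $h\not\equiv0$ in $\mathcal O$. Otherwise, $\Theta=0$, \eqref{hessian} and $\|D^2u\|_2=\|\Delta u\|_2$ force $\tau=0$. The level sets in $\mathcal O$ are then flat, and $\nabla u$ is locally constant along them. Fix $x_0\in\mathcal O$ and consider the hyperplane through $x_0$ orthogonal to $\nabla u(x_0)$. The set of its points where $\nabla u=\nabla u(x_0)$ is open and closed in it, so it is the whole hyperplane. This contradicts the decay of $\nabla u$.

Choose $x_0\in\mathcal O$ with $h(x_0)\ne0$, and let $\Sigma$ be the component of $\{u=u(x_0)\}\cap\mathcal O$ containing $x_0$. As $\Theta=0$, the hypersurface $\Sigma$ is totally umbilical, so it is an open subset of a round sphere. Near any point of $\Sigma$, the level sets $\{u=t\}$ are likewise pieces of spheres $|x-a(t)|=R(t)$. The functions $a$ and $R$ are smooth, since they can be expressed through $x$, $\nu$ and $H$. Differentiating $|x-a(u)|^2=R(u)^2$, we find
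\begin{equation}\label{speed}
\frac1g=\frac{|RR'+(x-a)\cdot a'|}{R}.
\end{equation}
So $1/g$ agrees locally on $\Sigma$ with an affine function. An affine function is determined by its values on an open piece of a sphere, hence the same one works on all of $\Sigma$. Therefore $g$ is bounded away from zero on $\Sigma$. It follows that $\Sigma$ is closed, that is, $\Sigma$ is the whole sphere.

The flow of $\nabla u/g^2$ now foliates a neighborhood of $\Sigma$ by compact umbilical level hypersurfaces, which are round spheres. If $n\ge5$, then $\tau=0$, and \eqref{speed} gives $a'=0$. The spheres are concentric, as required.

Let $n=4$, so that $\beta=3$ and $q=4$. By \eqref{divergence} and Lemma~\ref{vanishing},
$$
\dv(g^2\nabla u)=3\Phi(u)g^4\quad\mbox{near }\Sigma,\qquad\mbox{where }\Phi=f_*\circ z\mbox{ is continuous near }u(x_0).
$$
Take $F$ with $F'>0$ and $F''=-\Phi F'$. Then $v=F(u)$ satisfies $\dv(|\nabla v|^2\nabla v)=0$ near $\Sigma$. Let $\Psi$ be a M\"obius transformation that maps an annulus centered at $0$ onto the region between two of the above spheres. By conformal invariance, $v\circ\Psi$ solves the same equation in the annulus, and it is constant on each boundary sphere. It is thus the unique minimizer of $\int|\nabla v|^4$ with these boundary values. Hence $v\circ\Psi$ is radial, and so is $u\circ\Psi$.
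\end{proof}

We can now complete the proof of Theorem~\ref{thm2}. The transformed function of Lemma~\ref{annulus} is again an extremal, and we still call it $u$. Let $\mathcal O_1$ be the component of $\mathcal O$ that contains the annulus. By analyticity, $x_i\partial_ju-x_j\partial_iu=0$ in $\mathcal O_1$ for all $i,j$. So $u$ and $g$ are locally constant along the spheres $|x|=r$ inside $\mathcal O_1$. Since $g$ is continuous and vanishes on $\partial\mathcal O_1$, the set $\mathcal O_1$ is a union of such spheres, and $u$ is radial in it.

The field equal to $\nabla u$ in $\mathcal O_1$ and to $0$ elsewhere is Lipschitz, and it is the gradient of a radial function $u_1\in\D$. Put $u_2=u-u_1$ and $Z_i=\|\nabla u_i\|_q^q$. Then $Z_1>0$ and $Z_1+Z_2=1$, and Theorem~\ref{thm1} gives
$$
\Cn=E_0(u_1)+E_0(u_2)\ge\Cn\big(Z_1^{2/q}+Z_2^{2/q}\big).
$$
As $q>2$, this forces $Z_2=0$. Thus $u$ is radial, and Lemma~\ref{radial} identifies it. \qed

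\section{Proof of Theorem \ref{thm3}}\label{three}

Here $n=3$ and $q=6$. By Lemma~\ref{radial}, the best constant among radial functions is $\mathcal C_3=3^{4/3}S_3$. It remains to exhibit a function whose quotient is at most $3S_3$.

Let $W=(1+|x|^2)^{-1/2}$. It is an extremal for \eqref{sobolev} and solves $-\Delta W=3W^5$, so that $\|\nabla W\|_2^2=3\|W\|_6^6$. With $\Pi=\nabla\Delta^{-1}\dv$ as before, define $u$ by
$$
\nabla u=\Pi(We_1).
$$
Then $u\in\D$ and $\Delta u=\partial_1W$. Since $W$ is radial,
\begin{equation}\label{energy3}
\int_{\R^3}|\Delta u|^2\ud x=\frac13\|\nabla W\|_2^2=\|W\|_6^6 .
\end{equation}
On the other hand, by Plancherel's theorem and \eqref{energy3},
$$
3\int_{\R^3}W^5\partial_1u\ud x=\int_{\R^3}\nabla W\cdot\nabla\partial_1u\ud x=\int_{\R^3}\partial_1W\,\Delta u\ud x=\|W\|_6^6 .
$$
H\"older's inequality then yields $\|\nabla u\|_6\ge\|\partial_1u\|_6\ge\frac13\|W\|_6$. Therefore
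$$
S_3^*\le\frac{\|\Delta u\|_2^2}{\|\nabla u\|_6^2}\le3\,\frac{\|\nabla W\|_2^2}{\|W\|_6^2}=3S_3<3^{4/3}S_3 .
$$
This proves Theorem~\ref{thm3}. \qed

\end{document}
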